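\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\bin}{bin}
\DeclareMathOperator{\conv}{conv}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\def \P {\mathbb{P}}
\def \R {\mathbb{R}}
\def \Z {\mathbb{Z}}
\def \BB {\mathcal{B}}
\def \MM {\mathcal{M}}
\def \TT {\mathcal{T}}
\def \tran {\mathsf{T}}
\def \eps {\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

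\title[Covariance rigidity and private synthetic data]{Covariance rigidity, weak regularity, \\ and the limits of private synthetic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounds on the covariance loss yield efficient algorithms for differentially private synthetic data whose error on most marginals is $O(1/\sqrt{\log n})$. We prove that no efficient algorithm does essentially better. For Boolean data, if the lattice problem Ring-SIS is exponentially hard, every private algorithm with running time $T$ errs by $(\log T)^{-1/2-o(1)}$ on a constant fraction of the marginals. For data in a convex set given by a projection oracle, we obtain the sharp bound $c/\sqrt{\log T}$ unconditionally. A similar encoding shows that, under Gap-ETH, approximating Max-Cut within $\alpha n^2$ takes time $2^{\Omega(1/\alpha^2)}$, which matches the cost of weak Szemeredi regularity.
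\end{abstract}

\maketitle

\section{Introduction}

Let $x_1,\ldots,x_n \in \{0,1\}^p$ be the records of $n$ individuals. A synthetic data algorithm replaces them by new records $x'_1,\ldots,x'_{n'} \in \{0,1\}^p$. Each set $S \subset [p]$ of size $d$ defines a {\em $d$-dimensional marginal}, on which the algorithm makes the error
\begin{equation} \label{eq: err}
\err(S) = \Big| \frac1n \sum_{i=1}^n \prod_{j \in S} x_i(j) - \frac1{n'} \sum_{i=1}^{n'} \prod_{j \in S} x'_i(j) \Big|.
\end{equation}
One would like the algorithm to be private, fast and accurate. Ullman and Vadhan \cite{UV} showed that, if one-way functions exist, a private polynomial time algorithm cannot make all the errors \eqref{eq: err} small, even for $d=2$.

Boedihardjo, Strohmer and Vershynin \cite{BSV1} discovered that it can make {\em most} of them small. Their method partitions the data and averages each part, so its accuracy is governed by the {\em covariance loss} of a conditional expectation. The sharp bound on this loss is due to Jain, Sah and Sawhney \cite{JSS}. A short proof was given in \cite{BSV2}, where the bound is also read as a weak Szemeredi regularity lemma. For fixed $d$, fixed privacy level and $n \ge p^{1+\Omega(1)}$, the outcome is a polynomial time algorithm for which the root mean square of the errors \eqref{eq: err} is
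\begin{equation} \label{eq: rate}
O\big(1/\sqrt{\log n}\,\big).
\end{equation}

This rate is very slow: to halve the error, one must raise $n$ to the fourth power. It cannot be improved by choosing a better partition \cite[Proposition~3.14]{BSV1}. Can it be improved by a different kind of algorithm? It is known that the root mean square error cannot decay like a power of $n$ \cite{BSV1}. This leaves an exponential gap. It does not even exclude that any fixed percentage of the marginals, short of all of them, can be preserved with polynomially small error.

In this paper we show that \eqref{eq: rate} is essentially optimal among all efficient algorithms. Our main result (Theorem~\ref{thm: main}) assumes that a standard lattice problem is exponentially hard. It states that every private algorithm with running time $T$ has, on some input,
\begin{equation} \label{eq: main}
\err(S) \ge \frac{1}{\sqrt{\log T}\, (\log\log T)^{C}}
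\quad \text{for a constant fraction of all sets $S$ of size $d$.}
\end{equation}
This holds for every $d \ge 2$, with constants independent of $d$, and for very weak privacy parameters. We do not know how to remove the power of $\log \log T$ for Boolean data. In the setting of \cite[Section~7]{BSV2}, where the data lies in a convex set given by a projection oracle, we prove the sharp bound $c/\sqrt{\log T}$ without any assumption (Theorem~\ref{thm: convex}). We also show that the exponential cost of weak regularity is unavoidable in its best known application, the approximation of Max-Cut in dense graphs (Theorem~\ref{thm: maxcut}).

\medskip
The paper is organized as follows. We begin with the main new tool, a rigidity theorem for covariance matrices (Theorem~\ref{thm: rigidity}). Once signs of random projections are appended to a Boolean vector in dimension $m$, knowing {\em most} covariances to precision $o(1/\sqrt m)$ determines the mean of {\em every} bounded quadratic form. We then express the satisfiability of a circuit by such a form (Proposition~\ref{prop: quadratic}) and describe a small circuit whose solutions cannot be forged (Proposition~\ref{prop: forge}). These two steps adapt known techniques. The three ingredients are combined in Section~\ref{s: main}. Section~\ref{s: further} contains the other two lower bounds and a comparison with earlier work.

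\subsection{Notation}
Positive absolute constants are denoted by $C$ and $c$, and $a \lesssim b$ means $a \le Cb$. For a matrix, $\norm{\cdot}$ is the operator norm and $\norm{\cdot}_F$ is the Frobenius norm. We set $\sign(0)=1$ and $\kappa = \sqrt{2/\pi}$.

An algorithm $\mathcal A$ is {\em $(\eps,\delta)$-differentially private} if $\P\{\mathcal A(D) \in E\} \le e^\eps\, \P\{\mathcal A(D') \in E\} + \delta$ for all events $E$ and all datasets $D,D'$ that differ in one record. In Sections~\ref{s: forge} and \ref{s: main}, an algorithm with running time $T$ means a randomized Boolean circuit of size at most $T$, counting inputs and outputs. Other standard classical models change $\log T$ by a constant factor. We ignore the exponentially small errors made in sampling from a set whose size is not a power of two.

\section{Covariance rigidity}

\begin{theorem}[Covariance rigidity] \label{thm: rigidity}
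For all $\Lambda \ge 1$ and $\gamma \in (0,1)$ there is $\beta \in (0,1)$ such that, for all large $m$ and all $N \ge \beta^{-1} m \log m$, some $N \times m$ matrix $G$ has the following property.

Let $X$ be a random vector in $\{-1,1\}^m$ with $\norm{\E XX^\tran} \le \Lambda$, and let $Y = \sign(GX)$. Let $(X',Y')$ be any random vector in $[-1,1]^m \times [-1,1]^N$. Suppose that at most $\beta Nm$ entries of the matrix
$$
\E YX^\tran - \E Y'(X')^\tran
$$
exceed $\beta/\sqrt m$ in absolute value. Then
$$
\big| \E \ip{X}{WX} - \E \ip{X'}{WX'} \big| \le \gamma m
\quad \text{for every matrix $W$ with $\norm{W} \le 1$.}
$$
\end{theorem}

The difficulty lies in the exceptional entries. They make up a constant fraction of the matrix, their positions may depend on $G$, and they can be $\sqrt m$ times larger than a typical entry. We will show that entries of this size can only come from a component of low rank, and that a Gaussian matrix is nearly orthogonal to all sums of a low rank and a sparse matrix. The latter fact is an analytic relative of the rigidity of random matrices in the sense of Valiant \cite{Valiant}.

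Let $\MM$ be the set of $m \times m$ matrices with entries in $m^{-3}\Z \cap [-1,1]$. For $m \ge 3$ we have $|\MM| \le \exp(4m^2 \log m)$. Every $m \times m$ matrix with entries in $[-1,1]$ is within $m^{-2}$ of $\MM$ in the operator norm.

\begin{lemma} \label{lem: gaussian}
Let $\eta,\beta \in (0,1/2)$, let $m$ be large enough in terms of $\eta$ and $\beta$, and let $N \ge \beta^{-1} m \log m$. There is an $N \times m$ matrix $G$ with rows $g_1,\ldots,g_N$ that has the following properties.
\begin{enumerate}[\quad(a)]
\item We have $\frac1N \sum_u \norm{g_u}_2 \le 2\sqrt m$, and for all $z \in \R^m$,
$$
(1-\eta)\kappa \norm{z}_2 \le \frac1N \norm{Gz}_1 \le (1+\eta) \kappa \norm{z}_2.
$$
\item Let $W \in \MM$ satisfy $\norm{W} \le 2$, let $V$ be the range of a matrix in $\MM$, and let $S_1,\ldots,S_N \subset [m]$ satisfy $\sum_u |S_u| \le \beta Nm$. If $P_u$ denotes the orthogonal projection onto $V + \R^{S_u}$, then
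$$
\frac1N \sum_{u=1}^N \norm{P_u W^\tran g_u}_2^2 \lesssim \dim V + \beta \log(e/\beta)\, m.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ have independent $N(0,1)$ entries. The first bound in (a) holds with probability at least $1/2$ by Markov's inequality. The second is the usual embedding of $\ell_2^m$ into $\ell_1^N$. It holds with probability $1-o(1)$ because $N/m \to \infty$; see \cite[Lemma~2.1]{PV}.

For (b), fix $W$, $V$ and the sets $S_u$. The function $\xi(G) = (\sum_u \norm{P_u W^\tran g_u}_2^2)^{1/2}$ is $2$-Lipschitz in the Frobenius norm, and
$$
\E \xi^2 = \sum_u \norm{P_u W^\tran}_F^2 \le 4N (\dim V + \beta m).
$$
By Gaussian concentration, $\P\{\xi > \E \xi + 2t\} \le e^{-t^2/2}$. Put $H = \beta \log(e/\beta) Nm$, and note that $m^2 \log m \le H$. The number of choices of $W$, $V$ and the sets $S_u$ is at most $|\MM|^2 (e/\beta)^{\beta Nm} \le e^{9H}$. Taking $t^2 = 20H$ and a union bound, we see that (b) holds with probability at least $1-e^{-H}$.
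\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rigidity}]
Let $\eta = c\gamma^2$ with a small absolute constant $c$. Choose $\beta \le \eta$ so that
\begin{equation} \label{eq: beta}
\Lambda e^{1/\eta^2} \beta \log(e/\beta) \le \eta^2,
\end{equation}
and take $G$ from Lemma~\ref{lem: gaussian}.

\medskip
{\em Step 1: linear reconstruction.} Define
$$
A = \frac{\sqrt m}{\kappa N}\, G^\tran Y, \qquad A' = \frac{\sqrt m}{\kappa N}\, G^\tran Y'.
$$
For $y \in [-1,1]^N$ we have $\ip{G^\tran y}{z} \le \norm{Gz}_1$, with equality if $y = \sign(Gz)$. So part (a) of the lemma gives
\begin{equation} \label{eq: A}
\norm{A}_2, \norm{A'}_2 \le (1+\eta)\sqrt m, \qquad \ip{A}{X} \ge (1-\eta) m.
\end{equation}
Expanding the square, we find that $\norm{A-X}_2^2 \le 5\eta m$.

\medskip
{\em Step 2: cutting the spectrum.} Let $\Sigma' = \E X'(X')^\tran$, and let $r(\lambda)$ be the number of its eigenvalues that exceed $\lambda$. Then $\int_0^\infty r(\lambda)\, d\lambda = \tr \Sigma' \le m$. Hence there is $\lambda \in [\Lambda, \Lambda e^{1/\eta^2}]$ for which $r = r(\lambda)$ satisfies
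\begin{equation} \label{eq: rank}
\lambda r \le \eta^2 m,
\end{equation}
since otherwise the integral over this interval would exceed $m$. Let $P$ be the orthogonal projection onto the span of the top $r$ eigenvectors, and set $Z = (I-P)X'$. Consider the vectors
$$
c_u = \E Y_u X, \qquad c'_u = \E Y'_u X', \qquad h_u = c_u - \E Y'_u Z = (c_u - c'_u) + Pc'_u.
$$
For a unit vector $z$ we have $\ip{c_u}{z} \le \E |\ip{X}{z}| \le \sqrt\Lambda$. Since $\norm{\E ZZ^\tran} \le \lambda$, the same argument gives $\norm{\E Y'_u Z}_2 \le \sqrt\lambda$. Therefore
$$
\norm{h_u}_2 \le 2\sqrt\lambda.
$$

Let $S_u$ be the set of coordinates where $c_u - c'_u$ exceeds $\beta/\sqrt m$ in absolute value. By assumption, $\sum_u |S_u| \le \beta Nm$. The vector $c_u - c'_u$ is within distance $\beta$ of $\R^{S_u}$. Next, form an $m \times m$ matrix whose columns are an orthonormal basis of the range of $P$ followed by zero columns. Round it to a matrix in $\MM$, and let $V$ be the range of the result. Then $\dim V \le r$. Since $\norm{Pc'_u}_2 \le \sqrt m$, the vector $Pc'_u$ is within distance $m^{-3/2} \le \beta$ of $V$. In the notation of the lemma, we have shown that
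$$
\norm{h_u - P_u h_u}_2 \le 2\beta.
$$

\medskip
{\em Step 3: testing against $G$.} Let $W \in \MM$ with $\norm{W} \le 2$. By the definitions of $A$ and $A'$,
$$
\E \ip{A}{WX} - \E \ip{A'}{WZ} = \frac{\sqrt m}{\kappa N} \sum_u \ip{W^\tran g_u}{h_u}.
$$
By Step~2, $|\ip{W^\tran g_u}{h_u}| \le 2\sqrt\lambda\, \norm{P_u W^\tran g_u}_2 + 4\beta \norm{g_u}_2$. The Cauchy--Schwarz inequality, Lemma~\ref{lem: gaussian}, \eqref{eq: beta} and \eqref{eq: rank} now give
$$
\frac1N \sum_u |\ip{W^\tran g_u}{h_u}|
\lesssim \sqrt{\lambda r + \lambda \beta \log(e/\beta)\, m} + \beta \sqrt m
\lesssim \eta \sqrt m.
$$
Thus
\begin{equation} \label{eq: test}
\big| \E \ip{A}{WX} - \E \ip{A'}{WZ} \big| \lesssim \eta m.
\end{equation}

\medskip
{\em Step 4: restoring the top eigenvectors.} Use \eqref{eq: test} with $W = I$. Together with \eqref{eq: A}, it yields $\E \ip{A'}{Z} \ge (1-C\eta) m$. On the other hand, $\norm{A'}_2 \le (1+\eta)\sqrt m$ and $\norm{Z}_2 \le \norm{X'}_2 \le \sqrt m$. It follows that $\E \norm{A'-Z}_2^2 \lesssim \eta m$ and $\E \norm{Z}_2^2 \ge (1-C\eta) m$, with a larger $C$. Hence
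$$
\E \norm{X'-Z}_2^2 = \E \norm{X'}_2^2 - \E \norm{Z}_2^2 \lesssim \eta m.
$$
So in \eqref{eq: test} we may replace $A$ by $X$, and both $A'$ and $Z$ by $X'$, at a cost of $O(\sqrt\eta\, m)$. Finally, rounding an arbitrary $W$ with $\norm{W} \le 1$ to a matrix in $\MM$ changes each of the two quadratic forms by at most $1/m$. The theorem follows from the choice of $\eta$.
\end{proof}

\section{From circuits to quadratic forms} \label{s: quadratic}

To apply Theorem~\ref{thm: rigidity}, we need a bounded quadratic form whose near-maximizers reveal solutions of a given circuit. We also need maximizers whose second moment matrix is bounded.

\begin{proposition} \label{prop: quadratic}
There are absolute constants $\gamma \in (0,1)$ and $\Lambda, C \ge 1$ with the following property. Given a Boolean circuit $\Psi$ of size $s \ge 3$ and an integer $m \ge s \log^C s$, one can compute a number $\theta$ and an $m \times m$ matrix $W$ with $\norm{W} \le 1$ such that:
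\begin{enumerate}[\quad(a)]
\item from any input accepted by $\Psi$, one can generate a random vector $x \in \{-1,1\}^m$ with $\ip{x}{Wx} = \theta$ and $\norm{\E xx^\tran} \le \Lambda$;
\item from any $x \in \{-1,0,1\}^m$ with $\ip{x}{Wx} \ge \theta - \gamma m$, one can compute an input accepted by $\Psi$.
\end{enumerate}
All three computations take time polynomial in $m$.
\end{proposition}

We use the short PCP theorem of Ben-Sasson and Sudan \cite{BS} and Dinur \cite[Section~8]{Dinur} in the following form. The decoding statement is obtained in the usual way, by applying their PCP of proximity to the circuit that accepts the encodings of solutions of $\Psi$ under a linear-size error-correcting code \cite{Spielman}. The bound on occurrences comes from \cite{PY}.

\begin{theorem}[Short PCPs] \label{thm: pcp}
There are absolute constants $\gamma_0, C>0$ and three polynomial time algorithms. The first turns a circuit $\Psi$ of size $s \ge 3$ into a 3-CNF formula with $M \le s \log^C s$ clauses, in which each clause has three distinct variables and each variable occurs at most $C$ times. The second turns any input accepted by $\Psi$ into a satisfying assignment. The third turns any assignment that violates at most $\gamma_0 M$ clauses into an input accepted by $\Psi$.
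\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop: quadratic}]
{\em Step 1: the form.} Apply Theorem~\ref{thm: pcp}, and write each variable $z_j \in \{-1,1\}$ of the formula as a product $z_j = a_j b_j$ of two new signs. A clause becomes a condition on a vector $\xi \in \{-1,1\}^6$. It has $56$ solutions, which form $28$ pairs $\pm \sigma$. For each pair consider the two linear forms $L(\xi) = \ip{\sigma}{\xi} \pm 4\xi_1$. The sum of their absolute values equals
$$
2 \max\big( |\ip{\sigma}{\xi}|, 4 \big) = 8 + 4 \cdot \mathbf{1}_{\{\xi = \pm\sigma\}}.
$$
Introduce one more sign $w_L$ for each of these $56M$ forms, and let $Q = \sum_L w_L L$. This is a multilinear quadratic form in $m_0 \le 62M$ variables, and
\begin{equation} \label{eq: Q}
\max_w Q(a,b,w) = 228 M - 4 \cdot (\text{the number of clauses violated by } z).
\end{equation}
If $C$ is large then $m \ge m_0$. Add up $t = \lfloor m/m_0 \rfloor \ge m/(2m_0)$ copies of $Q$ on disjoint sets of variables, and leave the remaining variables unused. The coefficients of the sum are bounded, and each variable occurs in a bounded number of terms. So the sum equals $K \ip{x}{Wx}$, where $K$ is an absolute constant and $\norm{W} \le 1$. Let $\theta = 228 Mt/K$.

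\medskip
{\em Step 2: encoding.} Compute a satisfying assignment $z$. Independently in each copy, choose the signs $a_j$ uniformly at random and put $b_j = a_j z_j$. Put $w_L = \sign L(\xi)$ if $L(\xi) \ne 0$, and $w_L = \xi_1$ otherwise. Give the unused variables independent random signs. Then $\ip{x}{Wx} = \theta$ by \eqref{eq: Q}. Each coordinate of $x$ is an odd function of at most three of the random signs, so it has mean zero. Each random sign affects a bounded number of coordinates. Thus every row of $\E xx^\tran$ has a bounded number of nonzero entries, which proves (a).

\medskip
{\em Step 3: decoding.} By multilinearity, we can replace the zero coordinates of $x$ by signs, one at a time, without decreasing the form. By \eqref{eq: Q}, the $t$ resulting assignments violate at most $K\gamma m/4$ clauses in total. So one of them violates at most $31 K \gamma M$ clauses. For small $\gamma$, Theorem~\ref{thm: pcp} decodes it.
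\end{proof}

\section{Records that cannot be forged} \label{s: forge}

Next we need a circuit of size close to $\log T$ for which $T$ known solutions do not help to find a new one. This is a weak kind of digital signature. The construction below is not new in substance: it combines the tagged trapdoors of \cite{ABB,MP} with the rejection sampling of \cite{LW}. We include the proof because the number of known solutions is exponential in the security parameter.

Let $\ell$ be a large power of two, and let $q$ be the least prime with $q > \ell^5$ and $q \equiv 3 \pmod 8$, so that $q \le 2\ell^5$. Put
$$
R = \Z[t]/(t^\ell+1), \qquad R_q = R/qR, \qquad h = \lceil \log_2 q \rceil, \qquad w = 4h.
$$
For a vector over $R$, let $\norm{\cdot}_\infty$ be the largest absolute value of a coefficient. In the {\em Ring-SIS problem}, one is given a uniformly random $a \in R_q^{w+1}$ and must find a nonzero $y \in R^{w+1}$ with $\norm{y}_\infty \le 2\ell^3$ and $a \cdot y = 0$ in $R_q$.

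\begin{assumption}[Ring-SIS is exponentially hard] \label{as: sis}
There is $c_0 \in (0,1)$ such that, for all large $\ell$, no circuit of size $2^{c_0\ell}$ solves this problem with probability at least $2^{-c_0\ell}$.
\end{assumption}

The problem was introduced in \cite{LM1,PR}, where it is related to worst-case problems on ideal lattices. Exponential hardness for polynomial parameters is the standard conjecture; see e.g.\ \cite{LM2}.

Let $\BB \subset R$ be the set of polynomials of degree less than $\ell/2$ with coefficients in $\{0,1\}$. The order of $q$ modulo $2\ell$ is $\ell/2$, so $t^\ell+1$ is a product of two irreducible factors of degree $\ell/2$ modulo $q$. Consequently,
\begin{equation} \label{eq: invertible}
\text{the difference of any two distinct elements of $\BB$ is invertible in $R_q$.}
\end{equation}
For $z \in R_q$, expanding the coefficients in base two gives $z = \sum_{j=0}^{h-1} 2^j \bin_j(z)$, where each $\bin_j(z) \in R$ has coefficients in $\{0,1\}$.

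Given $T$, let $\ell$ be the least power of two with $2^{c_0 \ell} \ge T^8$. A {\em tag} is an element of $\BB$ of degree less than $\lceil 3 \log_2 T \rceil$. The set $\TT$ of tags satisfies $T^3 \le |\TT| \le 2T^3$. A {\em key} is a triple $(a,b,f) \in R_q^w \times R_q^h \times R_q$. We say that $(\tau,y,z) \in \TT \times R^w \times R_q$ is {\em valid} for this key if
\begin{equation} \label{eq: valid}
\norm{y}_\infty \le \ell^3 \quad \text{and} \quad a \cdot y + \sum_{j=0}^{h-1} b_j \bin_j(z) + \tau z = f \ \text{ in } R_q.
\end{equation}
Checking this takes $O(\log \ell)$ multiplications in $R_q$. With fast multiplication, validity is decided by a circuit $\Psi$ of size $\ell \log^{O(1)} \ell$, which is easily computed from the key.

A {\em sample} is obtained by choosing a uniformly random tag, and then a uniformly random valid triple with this tag. If there is no such triple, the sample consists of the tag alone and is called empty.

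\begin{proposition} \label{prop: forge}
Suppose that Assumption~\ref{as: sis} holds, $T$ is large, and $n \le T$. Draw a uniformly random key and $n$ independent samples. Then:
\begin{enumerate}[\quad(a)]
\item with probability at least $0.99$, no sample is empty;
\item a randomized circuit of size $T^3$ that receives the key and the samples has probability at most $0.01$ of producing a valid triple whose tag differs from the tags of all the samples.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: a key with a trapdoor.} Let $(a,f)$ be an instance of Ring-SIS. Choose $\tau^* \in \TT$ and $\rho_0,\ldots,\rho_{h-1} \in \BB^w$ independently and uniformly, and set $b_j = a \cdot \rho_j - 2^j \tau^*$. By \eqref{eq: invertible}, for distinct $\rho,\rho' \in \BB^w$ the element $a \cdot (\rho-\rho')$ is uniform in $R_q$. So the maps $\rho \mapsto a \cdot \rho$ form a universal hash family from a set of size $2^{2h\ell}$ to a set of size at most $2^{h\ell}$. Apply the leftover hash lemma \cite{HILL} for each $j$. It shows that the joint law of $(a,b,f,\tau^*)$ is within total variation distance $h 2^{-h\ell/2} \le 2^{-\ell}$ of the uniform law.

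Put $\rho(z) = \sum_j \bin_j(z) \rho_j \in R^w$, and note that $\norm{\rho(z)}_\infty \le h\ell$. For our key, the equation in \eqref{eq: valid} reads
\begin{equation} \label{eq: trapdoor}
a \cdot \big( y + \rho(z) \big) + (\tau - \tau^*) z = f.
\end{equation}

\medskip
{\em Step 2: sampling with the trapdoor.} Let $\tau \ne \tau^*$. Choose $y_0 \in R^w$ uniformly subject to $\norm{y_0}_\infty \le \ell^3 + h\ell$. Set
$$
z = (\tau-\tau^*)^{-1} (f - a \cdot y_0), \qquad y = y_0 - \rho(z),
$$
and accept if $\norm{y}_\infty \le \ell^3$. By \eqref{eq: trapdoor}, an accepted triple is valid, and each valid triple with tag $\tau$ arises from exactly one $y_0$, namely $y + \rho(z)$. So an accepted triple is uniform among the valid triples with tag $\tau$. We accept whenever $\norm{y_0}_\infty \le \ell^3 - h\ell$. A union bound over the $w\ell$ coefficients shows that this fails with probability at most $8h^2/\ell \le 1/2$.

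In particular, every tag other than $\tau^*$ has a valid triple. For a uniform key, a sample is therefore empty with probability at most $|\TT|^{-1} + 2^{-\ell}$. This proves (a).

\medskip
{\em Step 3: a forgery solves Ring-SIS.} Suppose that a circuit violates (b). Consider the event that it outputs a valid triple with tag $\tau^*$, while no sample has tag $\tau^*$. For a uniform key and an independent uniform $\tau^*$, this event has probability at least $0.01/|\TT|$. Passing to the key of Step~1 loses at most $2^{-\ell}$. Generating the samples as in Step~2, with at most $\ell$ attempts for each, loses at most $n2^{-\ell}$ more. On this event, \eqref{eq: trapdoor} shows that $(y+\rho(z),-1)$ solves the instance $(a,f)$. We have built a circuit of size at most $T^4$ that solves Ring-SIS with probability at least $T^{-4}$, contrary to the choice of $\ell$.
\end{proof}

\section{Application to differential privacy and synthetic data} \label{s: main}

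We can now state and prove the precise form of \eqref{eq: main}.

\begin{theorem}[Boolean data] \label{thm: main}
There are absolute constants $\beta_0, C > 0$ such that, under Assumption~\ref{as: sis}, the following holds for all large $T$. Put
$$
\mu = \log T \, (\log\log T)^C,
$$
and let $d \ge 2$, $p \ge d\mu$ and $n \ge \mu$. Consider an algorithm with running time $T$ that transforms $n$ records in $\{0,1\}^p$ into synthetic records in $\{0,1\}^p$. Suppose that it is $(\eps,\delta)$-differentially private with $\eps \le \log T$ and $\delta \le 1/(4n)$. Then there is an input on which, with probability at least $1/2$,
$$
\err(S) > 1/\sqrt\mu \quad \text{for more than } \beta_0 \binom{p}{d} \text{ sets $S$ of size $d$.}
$$
\end{theorem}

\begin{proof}
Call a set $S$ of size $d$ {\em bad} if $\err(S) > 1/\sqrt\mu$. Call the output {\em accurate} if at most a $\beta_0$ fraction of these sets are bad. Suppose that on every input the output is accurate with probability more than $1/2$. We will recover from the output the tag of one of the individuals.

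\medskip
{\em Step 1: the parameters.} Draw a key as in Section~\ref{s: forge}, and let $\Psi$ be its validity circuit. Apply Proposition~\ref{prop: quadratic} to $\Psi$, with a value $m = \ell \log^{O(1)} \ell$ that does not depend on the key. This gives $W$ and $\theta$. Apply Theorem~\ref{thm: rigidity} with the constants $6\Lambda$ and $\gamma$, and with $N = \lceil \beta^{-1} m \log m \rceil$. This gives $\beta$ and $G$. Put $\beta_0 = 10^{-6}\beta$. Since $\ell = O(\log T)$, a suitable choice of $C$ ensures that $\mu \ge 16N$ and $\mu \ge 16m/\beta^2$.

\medskip
{\em Step 2: the data.} Draw $n$ samples, with tags $\tau_1,\ldots,\tau_n$. Encode each sample independently as a vector $x \in \{-1,1\}^m$ by Proposition~\ref{prop: quadratic}(a), and compute $y = \sign(Gx)$. We call the $2m$ bits $(1 \pm x_v)/2$ and the $2N$ bits $(1 \pm y_u)/2$ the {\em literals} of $x$ and of $y$.

The record of this sample has three blocks of coordinates. The block $I_X$ holds equally many copies of each literal of $x$, as many as fit into $\lfloor p/(4d) \rfloor$ coordinates. The block $I_Y$ does the same for $y$. The remaining block $I_1$ is filled with ones. Since $p \ge 16dN$,
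\begin{equation} \label{eq: blocks}
\frac{p}{10d} \le |I_X|, |I_Y| \le \frac{p}{4d}.
\end{equation}
An empty sample gets the zero record.

Suppose that no sample is empty, and let $(X,Y)$ be uniformly distributed on the $n$ pairs $(x,y)$. Then $\ip{X}{WX} = \theta$. Given the samples, the $n$ matrices $xx^\tran$ are independent, have norm $m$, and have expectations of norm at most $\Lambda$. By the matrix Chernoff inequality \cite[Theorem~1.1]{Tropp}, their average satisfies
\begin{equation} \label{eq: empirical}
\norm{\E XX^\tran} \le 6\Lambda
\end{equation}
except with probability $m 2^{-6n\Lambda/m} \le 0.01$. Here we used that $n \ge m \log m$.

\medskip
{\em Step 3: the decoder.} The decoder sees only the key and the synthetic data. It picks a uniformly random set $J \subset I_1$ of size $d-2$, and a uniformly random copy of each literal. Denote the chosen coordinates by $i_v^\pm \in I_X$ and $j_u^\pm \in I_Y$. From each synthetic record $x'$ it forms the vectors with coordinates
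$$
X'_v = \big( x'(i_v^+) - x'(i_v^-) \big) \prod_{j \in J} x'(j), \qquad Y'_u = x'(j_u^+) - x'(j_u^-).
$$
It selects the record that maximizes $\ip{X'}{WX'}$. If the maximum is at least $\theta - \gamma m$, it computes a valid triple by Proposition~\ref{prop: quadratic}(b). Otherwise it fails.

Assume that the output is accurate and \eqref{eq: empirical} holds. Call a set of size $d$ {\em mixed} if it has exactly one element in $I_X$ and exactly one in $I_Y$. By \eqref{eq: blocks}, the fraction of mixed sets is at least
$$
d(d-1) \cdot \frac{|I_X|\,|I_Y|}{p^2} \cdot \Big( 1 - (d-2) \frac{p/(2d)}{p-2} \Big) \ge \frac1{400}.
$$
So at most a $400\beta_0$ fraction of the mixed sets are bad. If $u$, $v$ and the two signs are chosen uniformly, then $J \cup \{i_v^\pm, j_u^\pm\}$ is a uniformly random mixed set. Hence the expected fraction of pairs $(u,v)$ for which one of these four sets is bad is at most $1600\beta_0$. By Markov's inequality, this fraction is at most $\beta$ with probability at least $0.99$.

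Now regard $(X',Y')$ as a random vector by choosing the synthetic record uniformly. The number $\E Y_u X_v$ is a signed sum of the true marginals of the four sets, and $\E Y'_u X'_v$ is the same signed sum of their synthetic marginals. If none of the four sets is bad, these two numbers differ by at most $4/\sqrt\mu \le \beta/\sqrt m$. Theorem~\ref{thm: rigidity} then yields $\E \ip{X'}{WX'} \ge \theta - \gamma m$, and the decoder succeeds. Altogether, it produces a valid triple with probability at least $0.5 - 0.03 = 0.47$.

\medskip
{\em Step 4: the contradiction.} Each function $x \mapsto \sign\ip{g_u}{x}$ on $\{-1,1\}^m$ can be represented with integer weights of $O(m \log m)$ bits \cite{Muroga}. So the encoding, the algorithm and the decoder together form a circuit of size at most $T^3$. Let $\hat\tau$ be the tag that it outputs. By Proposition~\ref{prop: forge}(b),
$$
\P\big\{ \hat\tau \in \{\tau_1,\ldots,\tau_n\} \big\} \ge 0.46.
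$$
On the other hand, the records are independent given the key. If the $i$th record is replaced by zero, then $\hat\tau$ becomes independent of $\tau_i$, and equals it with probability at most $T^{-3}$. Privacy therefore gives $\P\{\hat\tau = \tau_i\} \le e^\eps T^{-3} + \delta$. Since $n \le T$, the sum over $i$ is at most $1/T + 1/4 < 0.46$. This contradiction proves the theorem.
\end{proof}

\begin{remark}[Optimality]
Fix $d \ge 2$, $\eps>0$ and $a \in (0,1)$, and let $\log^2 n \le p \le n^a$. By \eqref{eq: rate} and Theorem~\ref{thm: main}, under Assumption~\ref{as: sis} the best error of $(\eps,0)$-differentially private polynomial time algorithms is
$$
(\log n)^{-1/2+o(1)}.
$$
This is so whether we measure the errors \eqref{eq: err} by their root mean square, their mean, or their $(1-\beta_0)$-quantile. The condition on the dimension is nearly necessary. For $p = O(\log n)$, the linear program of \cite{Barak} runs in polynomial time and has polynomially small error.
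\end{remark}

\begin{remark}[Memorization]
Privacy was used only in the last lines of the proof. Up to that point we showed that {\em any} efficient and accurate generator discloses, with constant probability, the random tag of some individual.
\end{remark}

\section{Further lower bounds} \label{s: further}

\subsection{Convex constraints}
In \cite[Section~7]{BSV2}, both the true and the synthetic records lie in a convex subset $K$ of the unit Euclidean ball $B_2^p$, and the algorithm accesses $K$ through the metric projection $P_K$. Partitioning into $2^r$ parts gives error $O(1/\sqrt r)$ for the second moments, using $2^{O(r)} p/\eps$ records and $2^{O(r)}$ projections. This is optimal even if all other computation is free.

\begin{theorem}[Convex constraints] \label{thm: convex}
Let $2 \le n \le T$, $p \ge \lceil 48 \log T \rceil$, $\eps \le \log T$ and $\delta \le 1/(4n)$. Consider an algorithm that, for every closed convex set $K \subset B_2^p$, transforms $x_1,\ldots,x_n \in K$ into $x'_1,\ldots,x'_{n'} \in K$, and accesses $K$ only through at most $T$ evaluations of $P_K$. Suppose that it is $(\eps,\delta)$-differentially private for each fixed $K$. Then, for some $K$ and some input,
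$$
\E \Big\| \frac1n \sum_{i=1}^n x_i x_i^\tran - \frac1{n'} \sum_{i=1}^{n'} x'_i (x'_i)^\tran \Big\|_F \ge \frac{c}{\sqrt{\log T}}.
$$
\end{theorem}

The proof hides the data at the tips of thin spikes. Such bodies are familiar from lower bounds for computing the diameter of a convex set \cite{Brieden}.

\begin{proof}
Let $m = \lceil 48 \log T \rceil$. We will take $K \subset \R^m$, so we may assume that $p=m$. Let $x_1,\ldots,x_n$ be independent and uniform on the unit sphere, and set
$$
K = \conv\big( \tfrac12 B_2^m \cup \{x_1,\ldots,x_n\} \big).
$$
Define $K_i$ in the same way with $x_i$ omitted. Say that a vector $\nu$ {\em detects} $x_i$ if $\ip{\nu}{x_i} > \norm{\nu}_2/2$. By the standard bound on spherical caps, a vector independent of $x_i$ detects it with probability at most $e^{-m/8} \le T^{-6}$.

Let $x'$ be a uniformly chosen output record. Replace the $i$th input by $0$, and run the algorithm with $K_i$. This run is independent of $x_i$. So, except with probability $(T+1)T^{-6}$, the point $x_i$ is detected neither by $x'$ nor by any of the vectors $\nu = z - P_{K_i} z$, where $z$ is a query. In that case each query satisfies
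$$
\ip{\nu}{x_i} \le \norm{\nu}_2/2 \le \max_{y \in K_i} \ip{\nu}{y} = \ip{\nu}{P_{K_i} z},
$$
which implies that $P_K z = P_{K_i} z$. Thus the run does not change if we use $K$ in place of $K_i$. Now restore the $i$th input. By privacy, $x'$ detects $x_i$ with probability at most $e^\eps (T+1) T^{-6} + \delta$. Summing over $i$, we see that $x'$ detects some input with probability at most $2T^{-3} + 1/4 \le 1/2$.

If $x' \in K$ detects no input, then $\norm{x'}_2^2 \le \max_{y \in K} \ip{x'}{y} = \norm{x'}_2/2$, so $\norm{x'}_2 \le 1/2$. Hence $\E \norm{x'}_2^2 \le 5/8$, and the matrix in the theorem has expected trace at least $3/8$. Its expected Frobenius norm is then at least $3/(8\sqrt m)$. It remains to fix a realization of $x_1,\ldots,x_n$.
\end{proof}

\subsection{The cost of weak Szemeredi regularity}
The weak regularity lemma of Frieze and Kannan \cite{FK} approximates a graph to precision $\alpha$ by a partition into $2^{O(1/\alpha^2)}$ parts. Correspondingly, the maximum cut of a graph on $n$ vertices can be estimated within $\alpha n^2$ in time $2^{O(1/\alpha^2)} n^{O(1)}$; see \cite{FK,MS}. Random projections show that no other method achieves a better exponent.

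The {\em Gap Exponential Time Hypothesis} (Gap-ETH) \cite{Dinur2,MR} asserts that, for some $c,\gamma>0$, no randomized algorithm running in time $O(2^{cm})$ distinguishes satisfiable 3-CNF formulas with $m$ clauses from those in which every assignment violates at least $\gamma m$ clauses. By the linear-size reductions of \cite{PY}, it implies the following, for some constants $\Delta, c_1, \gamma_1 > 0$. No randomized algorithm running in time $O(2^{c_1 m})$ estimates within $\gamma_1 m$ the maximum cut of every graph with $m$ vertices and degrees at most $\Delta$.

\begin{theorem}[Dense Max-Cut] \label{thm: maxcut}
Under Gap-ETH, there is $c>0$ such that no randomized algorithm running in time $2^{c/\alpha^2} n^{O(1)}$ can, given $\alpha>0$ and a simple graph on $n$ vertices, estimate its maximum cut within $\alpha n^2$ with probability $2/3$.
\end{theorem}

\begin{proof}
Let $H$ be a graph with $m$ vertices and degrees at most $\Delta$, where $m$ is large. Let $k(x)$ be the size of the cut given by $x \in \{-1,1\}^m$, and let $k^* = \max_x k(x)$. Fix a small constant $\eta>0$, then a large integer constant $t$, and put $N = tm$.

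\medskip
{\em Step 1: a dense matrix.} Let $B$ be the oriented edge-vertex incidence matrix of $H$. The vector $Bx$ has $k(x)$ coordinates equal to $\pm 2$, and the others vanish. Let $G$ be a matrix of independent random signs with $N$ rows and one column for each edge. Each coordinate of $GBx$ has subgaussian norm $O(\sqrt{\Delta m})$. By Stirling's formula, its expected absolute value is $2\kappa\sqrt{k(x)} + O(1)$. If $t$ is large, Hoeffding's inequality and a union bound over $x$ show that with probability $0.99$,
$$
\Big| \frac1N \norm{GBx}_1 - 2\kappa\sqrt{k(x)} \Big| \le \eta \sqrt m \quad \text{for all } x \in \{-1,1\}^m.
$$
Repeat each column of $GB/\Delta$ exactly $t$ times. We get an $N \times N$ matrix $A$ with entries in $[-1,1]$. Its norm $\norm{A}_{\infty \to 1} = \max_{x,y \in [-1,1]^N} \ip{y}{Ax}$ satisfies
\begin{equation} \label{eq: norm}
\Big| \frac{\norm{A}_{\infty\to1}}{N^2} - \frac{2\kappa\sqrt{k^*}}{\Delta m} \Big| \le \frac{\eta}{\sqrt m}.
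\end{equation}

\medskip
{\em Step 2: a simple graph.} Take two vertices $(u,\pm1)$ for each row of $A$ and two vertices $(v,\pm1)$ for each column, so that $n=4N$. Join $(u,a)$ to $(v,b)$ with probability $(1-abA_{uv})/2$, and join all other pairs with probability $1/2$, independently. For $s \in \{-1,1\}^n$, set $y_u = (s_{u,1} - s_{u,-1})/2$ and $x_v = (s_{v,1} - s_{v,-1})/2$. A direct computation shows that the expected size of the cut given by $s$ is
$$
\frac{n^2 - (\sum_i s_i)^2}{8} + \ip{y}{Ax}.
$$
The maximum of this expression is $n^2/8 + \norm{A}_{\infty\to1}$; it is attained by giving opposite signs to the two vertices of each pair. By Hoeffding's inequality and a union bound, with probability $0.99$ all cuts are within $Cn^{3/2}$ of their expectations. For large $t$, this is at most $\eta N^2/\sqrt m$.

Now estimate the maximum cut of this graph with $\alpha = \eta/(16\sqrt m)$. By \eqref{eq: norm}, we learn $\sqrt{k^*}$ within $O(\Delta \eta \sqrt m)$. Since $k^* \le \Delta m$, for small $\eta$ this gives $k^*$ within $\gamma_1 m$. The running time is $2^{256 cm/\eta^2} m^{O(1)}$, and the success probability can be amplified by taking a median. For small $c$ this contradicts Gap-ETH.
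\end{proof}

\subsection{Comparison to the existing lower bounds}
The use of signatures against synthetic data is due to Dwork, Naor, Reingold, Rothblum and Vadhan \cite{DNRRV}. Ullman and Vadhan \cite{UV} added PCPs in order to reach marginals, and under stronger assumptions they also ruled out running times that are nearly exponential in $p$. Theorem~\ref{thm: main} follows their outline. Their argument forces an error only on the marginals that the PCP verifier inspects, which are a vanishing fraction of all marginals. Run with the ingredients of Sections~\ref{s: quadratic} and \ref{s: forge}, it would give our bound for the root mean square error. It would say nothing about algorithms that give up on a small fraction of the marginals, which is the relaxation that motivates \cite{BSV1}. Covariance rigidity is what excludes such algorithms.

The requirement to output records is essential. If estimates of the marginals may be released directly, polynomially small error is achievable in polynomial time for fixed $d$ \cite{DNT}. More recent work treats the hardness of private coresets \cite{Ghazi1} and the parameterized complexity of synthetic data \cite{Ghazi2}.

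For Max-Cut, treating a bounded degree graph as a dense one gives only the bound $2^{\Omega(1/\alpha)}$. Jain, Koehler and Risteski \cite{JKR} proved lower bounds under Gap-ETH when the error is measured relative to the Frobenius norm of the weights; that normalization admits sparse instances. Padding by a random-like dense instance goes back to Ailon and Alon \cite{AA}, and embeddings of $\ell_2$ were used to transfer hardness between matrix norms in \cite{BGGLT}.

\end{document}
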